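\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\EP}{EP}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\hG}{\widehat G}
\newcommand{\hM}{\widehat M}
\newcommand{\hn}{\widehat{\mathfrak n}}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bP}{{\bar P}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
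\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\KK}{\mathsf K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\len}{\operatorname{len}}

\title[Plancherel measures and Fargues--Scholze parameters]{Plancherel measures, Fargues--Scholze parameters, and Arthur's $R$-group conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field. We prove that the Plancherel measure attached to an irreducible representation of a Levi subgroup is, up to a positive constant, the product of Artin $\gamma$-factors of its Fargues--Scholze parameter predicted by Langlands. There is no restriction on $G$, on $p$, or on the representation. We deduce Arthur's conjecture on Knapp--Stein $R$-groups for every local Langlands correspondence that refines the one of Fargues and Scholze. We also show that supercuspidal reducibility points are always rational, and that the Fargues--Scholze correspondence for $\mathrm{Sp}_{2n}$ is the semisimplification of Arthur's.
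\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$, with residue field $\mathbb F_q$, Weil group $W_F$, and a nontrivial additive character $\psi_F$. Let $G$ be a connected reductive $F$-group, and let $P=MU$ and $\bP=M\bar U$ be opposite parabolic subgroups. For an irreducible smooth complex representation $\sigma$ of $M(F)$, the standard intertwining operators between the normalized inductions $I_P(\sigma\otimes\chi)$ and $I_\bP(\sigma\otimes\chi)$ satisfy
\[
J_{P|\bP}\,J_{\bP|P}=j(\sigma\otimes\chi)\cdot\mathrm{id},
\]
where $j$ is a nonzero rational function of the unramified character $\chi$ \cite[IV.3]{W}. Harish-Chandra's \emph{Plancherel measure} is $\mu=j^{-1}$. A change of Haar measures multiplies it by a positive constant. Its zeros and poles govern reducibility, $R$-groups, and the parameters of Hecke algebras.

Choiy and Goldberg \cite{CG} compare the $R$-groups of $SL_n$ and its inner forms by transferring $\mu$. Two general conjectures lie behind their work. Langlands \cite[Appendix II]{L2} predicted that $\mu$ is a product of two Artin $\gamma$-factors. Arthur \cite[\S7]{A1} predicted that $R$-groups can be read off from $L$-parameters.

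Fargues and Scholze \cite{FS} attach to every $\sigma$ a semisimple parameter $\varphi_\sigma\colon W_F\to{}^LM$, which is independent of auxiliary choices by \cite{Sch}. Since $\gamma$-factors depend only on semisimplifications, Langlands' prediction becomes a precise statement for all $G$. Let $\hn$ be the representation of ${}^LM$ on the Lie algebra of the unipotent radical of the dual parabolic, and put
\[
\mu^{\Gal}(\varphi)=\gamma(0,\hn\circ\varphi,\psi_F)\,\gamma(0,\hn^\vee\circ\varphi,\bar\psi_F).
\]

\begin{thmA}\label{A}
For every $G$, $P$ and $\sigma$ there is a constant $c>0$ such that
\[
\mu(\sigma\otimes\chi)=c\cdot\mu^{\Gal}(\varphi_{\sigma\otimes\chi})
\]
as rational functions of $\chi$. The constant depends on $\sigma$ only through its Bernstein component.
\end{thmA}

Now let $\sigma$ be a discrete series representation, and let $W(\sigma)$ be its stabilizer in $W_M=N_{G(F)}(M)/M(F)$. A reduced root $\alpha$ of the split centre $A_M$ defines a Levi subgroup $M_\alpha$ in which $M$ is maximal, and hence $\mu_\alpha$ and $\hn_\alpha$. Let $W'_\sigma$ be generated by the reflections in the roots with $\mu_\alpha(\sigma)=0$. It is a normal subgroup of $W(\sigma)$, and the Knapp--Stein $R$-group is $R_\sigma\cong W(\sigma)/W'_\sigma$.

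Let $\phi\colon W_F\times SL_2(\mathbb C)\to{}^LM$ be a bounded discrete parameter, with centralizer $S_\phi$ in $\hG$. The Weyl groups $W_\phi^\circ\subset W_\phi$ of $S_\phi^\circ\subset S_\phi$ are subgroups of $W_M$. Arthur's $R$-group is
\[
R_{\phi,\sigma}=(W_\phi\cap W(\sigma))/(W^\circ_\phi\cap W(\sigma)).
\]
We say that $\phi$ \emph{refines} $\varphi_\sigma$ if $w\mapsto\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$ is $\hM$-conjugate to $\varphi_\sigma$.

\begin{thmA}\label{B}
Let $\sigma$ be a discrete series representation of $M(F)$.
\begin{enumerate}
\item Let $m_i$ be the multiplicity of $|\cdot|^i$ in $\hn_\alpha\circ\varphi_\sigma$. Then $\mu_\alpha(\sigma)=0$ if and only if $2m_0>m_1+m_{-1}$.
\item If a bounded discrete parameter $\phi$ refines $\varphi_\sigma$, then
\[
W'_\sigma=W^\circ_\phi\subset W(\sigma)\subset W_\phi,\qquad\text{and hence}\qquad R_\sigma\cong R_{\phi,\sigma}.
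\]
\end{enumerate}
\end{thmA}

\begin{corA}\label{C}
\begin{enumerate}
\item Let $(G',M')$ be an inner form of $(G,M)$, possibly the trivial one. If $\varphi_{\sigma'}=\varphi_\sigma$, then $\mu(\sigma'\otimes\chi)$ is a positive constant times $\mu(\sigma\otimes\chi)$. If $\sigma,\sigma'$ are discrete series, then $W'_{\sigma'}=W'_\sigma$.
\item Let $P$ be maximal, $\sigma$ unitary supercuspidal, and $s$ real. If $I_P(\sigma\otimes\delta_P^s)$ is reducible, then $Ns\in\ZZ$. Here $N$ is the least common multiple of the integers $\langle2\rho_U,\alpha^\vee\rangle$, for $\alpha$ an absolute root in $U$.
\item For every irreducible representation $\pi$ of $\mathrm{Sp}_{2n}(F)$, the parameter $\varphi_\pi$ is the semisimplification of the parameter of $\pi$ constructed in \cite{A2}.
\end{enumerate}
\end{corA}

Part (1) is Shahidi's invariance conjecture \cite[Conjecture 9.4]{Sh} for these parameters, up to a positive constant.

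\subsection*{What is not proved}
Langlands also predicts that $c=1$ for suitable Haar measures. We do not determine $c$; it plays no role in the applications above. Arthur's conjecture presupposes that $\sigma$ has a parameter $\phi$. We do not prove that a bounded discrete refinement of $\varphi_\sigma$ always exists.

\subsection*{Previous results}
Shahidi \cite{Sh} proved the analogue of Theorem \ref{A} for generic representations of quasi-split groups, with his analytically defined $\gamma$-factors. With Artin factors, and including the constant, the formula is known for $GL_n$ and its inner forms \cite{Sh,AP} and for quasi-split classical groups \cite{A2,Mok,AGIKMS}. Such results apply to $\varphi_\sigma$ only when it has been compared with a classical correspondence. These comparisons use Shimura varieties; see \cite{DHKZ} and its references. As far as I know, they do not cover $\mathrm{Sp}_{2n}$ for general $n$. For tame constructions, Cotner and Feng \cite{CF} compute $\varphi_\sigma$ on inertia, and Ohara \cite{Oh} determines the Hecke algebra parameters. Solleveld \cite{So} studies these parameters for many other groups.

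For general $G$, the question answered by Theorem \ref{A} is posed by Chen \cite{Ch}. He obtains the formula up to a unit, for supercuspidal $\sigma$ with elliptic parameter, assuming the categorical local Langlands conjecture. We need none of these hypotheses. Arthur's $R$-group conjecture was known for particular families, including principal series \cite{Ke}, classical groups \cite{BZ,A2,Mok}, and inner forms of $SL_n$ \cite{CG,CL}.

\subsection*{Method}
The geometric Eisenstein series for $P$ and $\bP$ of a family of twists of $\sigma$ are two lattices in one generic object, as in Jantzen's sum formula. Comparing them through both constant term functors produces a linear functional $H$ on the graded representation ring of $\hM$. The value $H(1)$ is the order of vanishing of $j$ at $\sigma$. In negative degrees, Zastava spaces compute $H$ in terms of the $W_F$-cohomology of $\hn$. The trace formula of \cite{HKW} forces $H$ to satisfy a linear recurrence, and this recurrence recovers $H(1)$ from the negative degrees.

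Our use of Hecke filtrations follows Braverman--Gaitsgory \cite{BG} and Hamann \cite{Ha}. For Zastava spaces see \cite{BFGM,HHS}. Combining the spectral action with \cite{HKW} is an idea used by Fu \cite{Fu}.

\section{Reduction to an order of vanishing}\label{red}

The map $\sigma\mapsto\varphi_\sigma$ is compatible with character twists, contragredients, normalized parabolic induction, and homomorphisms inducing isomorphisms of adjoint groups \cite[Theorem I.9.6]{FS}.

Embed $\sigma$ in a representation induced from a supercuspidal representation $\tau$ of a Levi subgroup $M_0\subset M$. Then $j(\sigma\otimes\chi)=\prod_\alpha j_\alpha(\tau\otimes\chi)$, where $\alpha$ runs over the reduced roots of $A_{M_0}$ in $U$ \cite[IV.3]{W}. The function $\mu^{\Gal}$ factors in the same way. So it suffices to prove Theorem \ref{A} for $P$ maximal and $\sigma$ supercuspidal.

Both sides are unchanged when $G$ is replaced by $G_{\rm der}$ and $\sigma$ by a constituent of its restriction. Every irreducible representation of $(M\cap G_{\rm der})(F)$ is such a constituent. So the theorem depends only on $G_{\rm der}$. The centre $Z$ of $G_{\rm der}$ embeds in an anisotropic torus $T_0$: for a large finite Galois extension $F'/F$, the module $X^*(Z)$ is a quotient of a sum of copies of $\ZZ[\Gal(F'/F)]/(\text{norm})$. Replace $G$ by $(G_{\rm der}\times T_0)/Z$.

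\emph{Until Section \ref{app}, the centre of $G$ is an anisotropic torus, $P$ is maximal, and $\sigma$ is supercuspidal.}

Let $\xi=\det(\mathrm{Ad}\,|\Lie U)$, a character of $M$. Every unramified character of $M(F)$ has the form $\chi_a=a^{\mathrm{val}\circ\xi}$. As a central cocharacter of $\hM$, $\xi$ grades every representation $V=\bigoplus V_n$ of $\hM$, and $\hn=\hg_{>0}$. Put
\[
o(\sigma)=\operatorname{ord}_{a=1}j(\sigma\otimes\chi_a),\qquad d(\sigma)=m_1+m_{-1}-2m_0,
\]
where $m_i$ is the multiplicity of $|\cdot|^i$ in $\hn\circ\varphi_\sigma$. By the definition of $\gamma$-factors, $d(\sigma)$ is the order of $1/\mu^{\Gal}(\varphi_{\sigma\otimes\chi_a})$ at $a=1$.

\begin{prop}\label{key}
There is a real number $\kappa$, depending only on $(G,P)$, such that $o(\sigma)=d(\sigma\otimes|\xi|^\kappa)$ whenever the character $\det(\hn\circ\varphi_\sigma)$ is not unitary.
\end{prop}

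The unspecified twist $\kappa$ spares us from tracking half Tate twists. We remove it by symmetry.

\begin{proof}[Proof of Theorem \ref{A}, given Proposition \ref{key}]
By Silberger \cite[Theorem 1.6]{Si}, for a suitable unitary twist $\sigma_0$ of $\sigma$,
\begin{equation}\label{sil}
\mu(\sigma_0\otimes\chi_a)=c_0\prod_{\pm}\frac{(1-X^{\pm1})(1+X^{\pm1})}{(1-q_1^{-1}X^{\pm1})(1+q_2^{-1}X^{\pm1})}.
\end{equation}
Here $c_0>0$, the numbers $q_1,q_2\geq1$ are real, and $X$ is a positive integer power of $a$. So on each ray $\{\sigma\otimes\chi_a:a>0\}$ the function $o$ has finite support and sum zero. The same is true of $d$, because each irreducible constituent of $\hn_i\circ\varphi_\sigma$ contributes either nothing or the values $1,-2,1$. Proposition \ref{key} excludes exactly one point of each ray. Hence its formula holds for all $\sigma$.

Both $o$ and $d$ are invariant under $\sigma\mapsto\sigma^\vee$. For $o$ this follows from the adjointness of intertwining operators. Therefore
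\[
d(\sigma\otimes|\xi|^\kappa)=o(\sigma)=o(\sigma^\vee)=d(\sigma\otimes|\xi|^{-\kappa}).
\]
If $\kappa\neq0$, then $d$ is periodic on every ray, hence zero. In either case $o=d$.

Thus $\mu/\mu^{\Gal}$ has no zeros or poles on $\mathbb C^\times$, and is a monomial in $a$. As $a\to\infty$, $\mu$ has a positive limit by \eqref{sil}, and $\mu^{\Gal}$ tends to a power of $q$. So the ratio is a positive constant.
\end{proof}

We now fix $\sigma$ as in Proposition \ref{key}. Put $\varphi=\varphi_\sigma$, and let $S$ be its centralizer in $\hM$. This is a reductive group containing the image of $\xi$. Write $\KK(\cdot)$ for representation rings. Then $\KK(\hM)\to\KK(S)$ is a map of graded rings.

\section{Sheaves on $\Bun_G$}

\subsection{Background}
Fix $\ell\ne p$ and identify $k=\overline{\mathbb Q}_\ell$ with $\mathbb C$. For a $k$-algebra $\Lambda$ we use the six-functor formalism $D(-,\Lambda)$ of \cite{HHS}. It is obtained by base change from the formalism of \cite{Sch}, where the results of \cite{FS} are carried over. It satisfies excision, and it agrees with that of \cite{FS} on $\Bun_G$.

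Let $i_b$ denote the inclusion of the stratum indexed by $b\in B(G)$. We identify a representation of $G(F)$ with its extension by zero from the open stratum $b=1$. An object is ULA if its stalks are admissible complexes. We call it \emph{finite} if it is compact and ULA. Over $k$ this means that the cohomology of its stalks has finite total length. The complex $\RHom$ from a compact object to a ULA object is perfect. We use the following facts, for both $G$ and $M$.

\smallskip
\emph{Hecke operators} \cite[VI, IX.2]{FS}. A representation $V$ of $({}^LG)^r$ gives a Satake sheaf $\cS_V$ and a functor $T_V\colon D(\Bun_G)\to D(\Bun_G\times(\Div^1)^r)$. Its values are $W_F^r$-equivariant objects of $D(\Bun_G)$, and pushforward along $(\Div^1)^r$ is $W_F^r$-cohomology. These functors are compatible with permutations and with restriction to diagonals (fusion). On affine Grassmannians, the constant term functor corresponds to restriction to a dual Levi subgroup, up to the usual shift and Tate twist.

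Forgetting the Weil action, $T_V$ is defined for $V\in\Rep\hG$. It preserves compact and ULA objects, $T_VT_{V'}=T_{V\otimes V'}$, and $T_{V^\vee}$ is left and right adjoint to $T_V$. Fix $\Fr\in W_F$ of positive degree acting trivially on $\hG$. It still acts on $T_V$.

\smallskip
\emph{Spectral action} \cite[X.1.1, IX.7.3]{FS}. Perfect complexes on $Z^1(W_F,\hG)/\hG$ act on $D(\Bun_G)$. The tautological bundle $\underline V$ acts by $T_V$, compatibly with Weil groups and permutations. The ring of global functions, the \emph{spectral centre}, commutes with $T_V$. It acts on a representation induced from an irreducible $\tau$ by evaluation at $\varphi_\tau$.

\smallskip
\emph{Eisenstein series} \cite[Theorem 1.2.1, \S2.1]{HHS}. For $Q\in\{P,\bP\}$ consider $\Bun_M\xleftarrow{\mathfrak q}\Bun_Q\xrightarrow{\mathfrak p}\Bun_G$. Let $\mathrm{IC}_Q$ be the local system attached to $\delta_Q^{1/2}$, shifted by $\dim\Bun_Q$. Its square is the dualizing complex of $\mathfrak q$. Put
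\[
E_Q=\mathfrak p_!(\mathfrak q^*(-)\otimes\mathrm{IC}_Q),\qquad C_Q=\mathfrak q_!(\mathfrak p^*(-)\otimes\mathrm{IC}_Q).
\]
Then $E_Q$ preserves finite objects, $C_Q$ preserves ULA objects, and $E_{\bar Q}$ is left adjoint to $C_Q$. On representations of $M(F)$ we have $E_Q=I_Q$. Also $i_1^*C_Q=r_Qi_1^*$, where $r_Q$ is the normalized Jacquet functor. All these functors commute with extension and restriction of scalars.

\subsection{Degrees and twists}
The degree of an $M$-bundle $\cF$ is the degree of the line bundle $\xi(\cF)$. We orient Hecke operators so that $T_V$ raises degrees by $n$ when $V\in\Rep\hM$ has degree $n$. The opposite orientation changes parameters by the Chevalley involution, which does not affect Proposition \ref{key}.

Choose a cocharacter $y$ of $A_M$ that is positive on the roots in $U$. It is a character of $\hM$ of degree $w_0=\langle\xi,y\rangle>0$, and $T_y$ translates $\cF$ to $\cF\otimes y(\mathcal O(1))$. Let $V^y$ be the irreducible representation of $\hG$ of highest weight $y$. Its top graded piece is the character $y$. In particular, every other Weyl conjugate of $y$ has smaller degree. We shall also use:
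\begin{equation}\label{gen}
\text{every irreducible $v\in\Rep\hM$ has the form $V_n\otimes V'_{n'}$ with $V,V'\in\Rep\hG$.}
\end{equation}
Indeed, for large $e$, $v\otimes y^e$ is the top piece of an irreducible representation of $\hG$, and $y^{-e}$ is the bottom piece of another.

For $a\in\Lambda^\times$, the character $\chi_a$ extends through $\xi$ to a local system on $\Bun_M$. For $A\in D(\Bun_M,k)$, let $A\tw a$ be the twist of $A\otimes\Lambda$ by it. A modification of degree $n$ at $x$ replaces $\xi(\cF)$ by $\xi(\cF)(nx)$. So for $V$ of degree $n$,
\begin{equation}\label{twist}
T_V(A\tw a)=(T_VA)\tw a\otimes\omega_a^n,
\end{equation}
where $\omega_a$ is the unramified character of $W_F$ attached to $a$. We have $\omega_a(\Fr)=a^f$ for a fixed integer $f\ne0$.

Put $R=k[[z-1]]$ and $K=k((z-1))$. Write $\widetilde A$, $A_R$ and $A_K$ for $A\tw z$ over $k[z^{\pm1}]$, $R$ and $K$ respectively.

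\subsection{The multiplicity functor}
Viewed over $k$, the representation $\widetilde\sigma$ is finitely generated and projective, because $\sigma$ is supercuspidal and $A_M$ has rank one. Let $C$ be a ULA object on $\Bun_M$ over $k$ or $R$. Multiplication by $z$ on $\widetilde\sigma$ induces an endomorphism $x$ of the perfect complex $\RHom_k(\widetilde\sigma,C)$. Let $\Phi(C)$ be the direct summand on which $x-1$ is topologically nilpotent. If its cohomology has finite length, put
\[
\len(C)=\sum_i(-1)^i\dim_kH^i\Phi(C).
\]
The complex $\Phi(C)$ depends only on $i_1^*C$, and $\Phi(A_R)=\Phi(A)\otimes_kR$. The action of $A_M(F)$ shows that $x$ has finite order when $C=\sigma$. Hence $\Phi(\sigma)=k$.

\begin{lem}\label{beta}
There is an additive map $\beta\colon\KK(S)\to\ZZ$, with $\beta(1)=1$ and vanishing in nonzero degrees, with the following property. Let $V\in\Rep\hM$, and let a group $\Gamma$ act on the bundle $\underline V$. Then
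\[
[\Phi(T_V\sigma)]=(\mathrm{id}\otimes\beta)[\underline V_\varphi]
\]
in the Grothendieck group of finite-dimensional representations of $\Gamma$. Here the fibre $\underline V_\varphi$ is viewed as a representation of $\Gamma\times S$.
\end{lem}

\begin{proof}
Take the additive category of the bundles $\underline V$, on the component of $\varphi$. Its Hom modules are finite over the spectral centre. Complete them at $\varphi$, and let $\mathcal T$ be the idempotent completion of the result. The spectral centre acts on $T_V\sigma$ through $\varphi$. So $\underline V\mapsto H^*\Phi(T_V\sigma)$ extends to an additive functor from $\mathcal T$ to finite-dimensional graded vector spaces.

The fibre functor $\mathcal T\to\Rep S$ is full, because the orbit of $\varphi$ is closed and $\hM$ is linearly reductive. An endomorphism of $\underline V$ that is invertible at $\varphi$ has unit determinant, so it is invertible in $\mathcal T$. Thus idempotents and isomorphisms lift. Every irreducible representation of $S$ occurs in some $V$. So the fibre functor is bijective on isomorphism classes, and the Euler characteristic of our additive functor defines $\beta$. Its first two properties are clear.

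Let $\rho$ be an irreducible representation of $\Gamma$. Choose $e\in k[\Gamma]$ acting as a rank one idempotent on $\rho$, and as zero on all other constituents of $\underline V_\varphi$ and $H^*\Phi(T_V\sigma)$. Consider the summand of $\underline V$ in $\mathcal T$ on which $e-1$ is topologically nilpotent. Its fibre has the class of the coefficient of $\rho$ in $[\underline V_\varphi]$. Its Euler characteristic is the coefficient of $\rho$ in $[\Phi(T_V\sigma)]$.
\end{proof}

\subsection{The Euler pairing}
For finite $X,Y\in D(\Bun_G,k)$, let $\EP(Y,X)$ be the Euler characteristic of $\RHom(Y,X)$.

\begin{lem}\label{EP}
There is a monic polynomial $\mathsf p$ with integer coefficients such that $\EP(Y,\mathsf p(T_{V^y})[X])=0$ for all finite $X,Y$.
\end{lem}

\begin{proof}
The object $Y$ is an iterated extension of shifts of objects $i_{b!}\pi$, with $\pi$ irreducible. We have $\RHom(i_{b!}\pi,X)=\RHom_{G_b(F)}(\pi,i_b^!X)$, and $i_b^!X$ is admissible. If $b$ is not basic, then $G_b(F)$ has noncompact centre, and the Euler characteristic vanishes. If $b$ is basic, then $i_b^!=i_b^*$ and the centre is compact. In that case the Euler characteristic is the $L^2$ pairing of characters on the regular elliptic set \cite[III.4]{SS}.

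So $\EP(-,X)=0$ if and only if the stalks of $X$ at all basic $b$ have zero character on the regular elliptic set. By adjunction, such classes form a Hecke-stable subgroup. The quotient by this subgroup embeds in the space of functions on conjugacy classes of pairs $(b,g)$, with $b$ basic and $g\in G_b(F)$ strongly regular elliptic.

By \cite[Theorem 6.5.2]{HKW}, $T_V$ acts on these functions by a formula
\[
(T_V\Theta)(b,g)=\pm\sum_{\lambda\in X_*(T)}\dim V[\lambda]\,\Theta(b_\lambda,g_\lambda)
\]
for irreducible $V$. Here $T$ is the centralizer of $g$, and $g_\lambda$ is stably conjugate to $g$. The torus $T$ is anisotropic, so a stable class contains at most $|H^1(F,T)|$ classes of pairs. This number is bounded. Hence $T_{V^y}$ acts on each stable class by an integer matrix of bounded size with bounded entries. Let $\mathsf p$ be the product of the finitely many characteristic polynomials that occur.
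\end{proof}

\section{The main cell}\label{main}

Let $Q,Q'\in\{P,\bP\}$. By base change, $C_QE_{Q'}$ is given by the correspondence
\[
\cY=\Bun_Q\times_{\Bun_G}\Bun_{Q'}\longrightarrow\Bun_M\times\Bun_M,
\]
with kernel $\mathrm{IC}_Q\boxtimes\mathrm{IC}_{Q'}$. Define the \emph{main cell} of $\cY$ as follows. If $Q=Q'$, it is the locus where the two reductions agree. If $Q\neq Q'$, it is the locus where they are opposite at the generic point of the curve.

Let $\cV=\bigwedge^{\dim U}\Lie G$. Its top $y$-weight is $w_0$, and the top weight space is the line $\xi$, with stabilizer $P$. Let $\lambda$ be the projection onto this line; it is $\bP$-equivariant. A $P$-reduction of a $G$-bundle $\mathcal E$, with Levi bundle $\cF_1$, is determined by a line subbundle $\xi(\cF_1)\subset\cV(\mathcal E)$. A $\bP$-reduction with Levi bundle $\cF_2$ gives a quotient $\cV(\mathcal E)\to\xi(\cF_2)$. The composite
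\begin{equation}\label{sec}
\xi(\cF_1)\longrightarrow\xi(\cF_2)
\end{equation}
vanishes exactly where the reductions are not opposite. It is a closed condition on the base that a section of a vector bundle vanish identically. So the main cell is closed for $Q=Q'$ and open for $Q\ne Q'$.

Let $Z_{Q,Q'}$ and $N_{Q,Q'}$ be the functors defined by the main cell and by its complement. By excision, $C_QE_{Q'}$ is an extension of these two functors in some order. We have $Z_{Q,Q}=\mathfrak q_!\mathfrak q^!=\mathrm{id}$, since the fibres of $\mathfrak q$ are iterated extensions of Banach--Colmez stacks and have trivial homology. Also $Z_{\bP,P}=\bigoplus_{n\ge0}Z^n$, where $n=\deg\cF_2-\deg\cF_1$. For $n=0$ the reductions are opposite everywhere, so $Z^0=\mathrm{id}$.

Write $\psi^m$, for $m\in\ZZ$, for the Adams operations on $\KK(S)$. On characters, $\psi^mL(s)=L(s^m)$. In particular $\psi^0L=\dim L$.

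\begin{prop}\label{zas}
Let $A$ be finite over $k$ and $n>0$. Then $Z^nA_R$ is finite and $Z^nA_K=0$. Moreover, there is $\kappa$, depending only on $(G,P)$, such that for all $u,v\in\Rep\hM$,
\[
\sum_{n>0}\len(T_uZ^nT_v\sigma_R)=\sum_{m>0}\beta(uv\,\psi^mL),\qquad L=L_1+L_{-1}-2L_0\in\KK(S).
\]
Here $L_i$ is the $|\cdot|^i$-isotypic subspace of $\hn\circ\varphi_{\sigma\otimes|\xi|^\kappa}$.
\end{prop}

Both sums are finite for degree reasons. Exchanging $P$ and $\bP$ gives the same statement for $Z_{P,\bP}$, with a class $L'$ concentrated in negative degrees.

\begin{proof}
The zero divisor of \eqref{sec} maps the degree $n$ part of the main cell to $\Div^n=(\Div^1)^n/S_n$. Away from this divisor, the two reductions identify $\cF_1$ with $\cF_2$, and $\mathcal E$ with the induced $G$-bundle.

Let $\Gr_\bP^m$ be the part of $\Gr_\bP$ that raises the degree by $m$. By Beauville--Laszlo gluing, the fibre over $\cF_1$ and a divisor $\sum m_cx_c$, with the $x_c$ distinct, is the product of the $\cF_1$-twists at the $x_c$ of the spaces
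\[
\mathfrak F_{m_c}=\Gr_U\cap\Gr_\bP^{m_c}.
\]
The bundle $\cF_2$ is given by the maps $\mathfrak F_m\to\Gr_M$. Let $\cK_m$ be the $!$-pushforward of the constant sheaf along this map, viewed on the local Hecke stack of $M$ over $\Div^1$.

\smallskip
\emph{Step 1: $\cK_m$ is built from Satake sheaves.} Write $B^+=B^+_{\rm dR}$, with uniformizer $t$. We claim that for $e\gg m$, translation by $y(t)^e$ identifies $\mathfrak F_m$ with the intersection of $\Gr_\bP^{m-ew_0}$ and the Schubert cell of $y(t)^e$. This can be checked on geometric points. A point $g$ lies in $\Gr_\bP^i$ exactly when the vector $\lambda\circ g$ has pole order $i$.

The orbit map $g\mapsto\lambda\circ g$ is a closed immersion on $U$, since unipotent orbits in affine varieties are closed. So points of $\mathfrak F_m$ have bounded poles. Hence $y(t)^e\mathfrak F_m\subset U(B^+)y(t)^e$ for large $e$.

Conversely, suppose that $hy(t)^e\in\Gr_\bP^{m-ew_0}$, with $h\in G(B^+)$ and $e>m$. Then $\lambda\circ h$ vanishes modulo $t$ on all $y$-weights less than $w_0$; otherwise the pole order would be at least $e-ew_0$. So $h$ lies in $\bP$ modulo $t$, and $h\in U(B^+)\bP(B^+)$. The group $\bP(B^+)$ fixes the point $y(t)^e$. This proves the claim.

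Thus $\cK_m$ is a translate of a summand of the constant term of $\iota_!k$, where $\iota$ is the inclusion of a Schubert cell. Since $\iota_!k$ is ULA, $\cK_m[m]$ is an iterated extension of sheaves $\cS_V[i]$, with $V$ irreducible representations of ${}^LM$, Tate twists being allowed \cite[VI.6, VI.7]{FS}. Let $\cW_m$ be the direct sum of the corresponding $V[i]$, and put $\cW_0=k$.

The weights $\nu$ of these $V$ lie in the coroot lattice of $G$. So $\langle2\rho_M,\nu\rangle\equiv\langle\xi,\nu\rangle=m\pmod 2$. Hence the total cohomology of $\cS_V[-m]$ lies in even degrees. For these sheaves the geometric and Tannakian commutativity constraints agree. So permutations act on the graded pieces of external products of the $\cK_m$ by the Koszul sign rule for the complexes $\cW_m$.

\smallskip
\emph{Step 2: the class of $\cW_m$.} We claim that, for some $\kappa_0\in\frac12\ZZ$,
\begin{equation}\label{GK}
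[\cW_m]=[\Sym(\fl)_m],\qquad \fl=\bigoplus_{i>0}\fl_i,\quad\fl_i=\big(\hn_i\oplus\hn_i(1)[1]\big)(\kappa_0i),
\end{equation}
as virtual representations of ${}^LM$.

The centre of $G$ is connected. So $(G,P,M)$ is a twist of a quasi-split triple by a basic element of the Levi subgroup, and this twist identifies the stacks of bundles and the Hecke operators \cite[III.4]{FS}. In this step we may therefore assume that $G$ is quasi-split. Choose a maximal torus and a Borel subgroup $T\subset B_M\subset M$, and put $B'=B_M\bar U$.

It suffices to compare characters at elements $sw$, where $s\in\widehat T$ and $w\in W_F$ induces the $r$-th power of geometric Frobenius, with $r>0$. Take constant terms to $T$. Up to a Tate twist proportional to $m$, the coefficient of a $w$-fixed weight $\nu$ in the character of $\cW_m$ is
\[
\delta_{B'}^{1/2}(\nu)\operatorname{tr}\big(w\mid R\Gamma_c(\Gr_U\cap\Gr_{B'}^\nu)\big).
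\]
Here $\Gr^\nu_{B'}$ is the semi-infinite orbit corresponding to $\nu$, and the modulus character is computed with $q^r$.

The group $G$ is the twist of a split group over $\mathcal O_F$ by pinned automorphisms $\theta_w$. For the split group, the constant terms of $\iota_!k$ to $T$ are locally constant over $\operatorname{Spd}\mathcal O_F$ \cite[VI.6]{FS}, and they are equivariant for pinned automorphisms. By Step 1 and the Lefschetz formula, the trace is therefore the number of $\mathbb F_{q^r}$-points of the same intersection in the Witt vector Grassmannian of the unramified group defined by $\theta_w$.

The sum over all $\nu$ is then the integral over $U$ of the spherical vector in an unramified principal series induced from $B'$. By the Gindikin--Karpelevich formula in Langlands' form \cite{L1}, this integral is
\[
\det(1-q^{-r}sw\mid\hn)\,/\,\det(1-sw\mid\hn).
\]
This is the character of $\Sym(\hn\oplus\hn(1)[1])$, which proves \eqref{GK}.

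\smallskip
\emph{Step 3: stratification.} Let $\Conf_r\subset(\Div^1)^r$ be the complement of the diagonals. The space $\Div^n$ is stratified by partitions $\mathbf m=(m_1,\dots,m_r)$ of $n$. The stratum of $\mathbf m$ is $\Conf_r/\Sigma_{\mathbf m}$, where $\Sigma_{\mathbf m}\subset S_r$ is the stabilizer of $\mathbf m$.

Over a divisor $D$ we have $\xi(\cF_2)=\xi(\cF_1)(D)$. So the kernel $\mathrm{IC}_\bP\boxtimes\mathrm{IC}_P$ is the shift by $n$ of a local system from $\Div^n$, whose pullback to $(\Div^1)^n$ is $k(\pm\frac12)^{\boxtimes n}$. Absorb this twist into the $\cW_m$ and $\kappa_0$, and let $\kappa$ be the resulting exponent. By Step 1, $Z^nA_R$ is an iterated extension of direct summands whose sum is
\begin{equation}\label{pieces}
\bigoplus_{\mathbf m}R\Gamma_c\big(\Conf_r,\,T_{\cW_{m_1}\boxtimes\dots\boxtimes\cW_{m_r}}A_R\big)^{\Sigma_{\mathbf m}}.
\end{equation}

For a semisimple representation $\rho$ of $W_F$, let $\rho^{(c)}$ be its $|\cdot|^c$-isotypic part. The cohomology of inertia is $\rho^{I_F}$ in degree $0$ and $\rho^{I_F}(-1)$ in degree $1$. For $i\neq0$, the element $z^i-1$ is a uniformizer of $R$. Hence
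\begin{equation}\label{coh}
R\Gamma(W_F,\rho\otimes\omega_z^i)\cong\rho^{(0)}[-1]\oplus\rho^{(1)}[-2],
\end{equation}
where $R$ acts on the right side through $k$.

By \eqref{twist} and \eqref{coh}, the cohomology of $(\Div^1)^r$ with coefficients in $T_VA_R$ is finite and $R$-torsion whenever $V$ has positive degree in each factor. By fusion, excision and induction on $r$, the same holds for $\Conf_r$. This proves the first assertion. The functor $T_u$ commutes with the construction \eqref{pieces}. So it remains to compute $\len$ of \eqref{pieces} for $A=T_{u\otimes v}\sigma$.

\smallskip
\emph{Step 4: symmetric powers.} This length depends only on the classes $[\cW_m]$. Indeed, for each $\mathbf m$ it is the average of the supertraces of the elements $g\in\Sigma_{\mathbf m}$. Only summands of the external product fixed by $g$ contribute to the supertrace of $g$. Replacing $V$ by $V[1]$ along one cycle of $g$ changes the sign of such a contribution. So even shifts do not matter, and a summand $V\oplus V[1]$ of $\cW_m$ contributes nothing. We may therefore take $\cW_m=\Sym(\fl)_m$.

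Consider on $\Bun_M\times\Div^n$ the object
\[
\bigoplus_r\Big(\bigoplus_{i_1+\dots+i_r=n}\mathrm{add}_!\,T_{\fl_{i_1}\boxtimes\dots\boxtimes\fl_{i_r}}A_R\Big)^{S_r},\qquad\mathrm{add}(x_1,\dots,x_r)=\sum_c i_cx_c.
\]
A fibre of $\mathrm{add}$ consists of the ways of distributing the indices among the points of a divisor with the right multiplicities. By fusion, the pullback of this object to the configuration space of $\mathbf m$ is $T_{\boxtimes_c\Sym(\fl)_{m_c}}A_R$. So its pushforward to $\Bun_M$ has the same length as \eqref{pieces}. Summing over $n$, the required length is
\[
\sum_{r>0}\len\big(R\Gamma(W_F^r,T_{\fl^{\boxtimes r}}A_R)^{S_r}\big).
\]
Apply Lemma \ref{beta} to $u\otimes v\otimes\fl_{i_1}\otimes\dots\otimes\fl_{i_r}$, with $\Gamma=W_F^r\rtimes\mathrm{Stab}(i_1,\dots,i_r)$. Together with \eqref{twist} and the K\"unneth formula, it turns this sum into
\[
\sum_{r>0}\beta\big(uv\,[\Sym^r_R\mathcal C]\big),\qquad\mathcal C=\bigoplus_iR\Gamma\big(W_F,(\fl_i\circ\varphi)\otimes\omega_z^i\big).
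\]
Here the symmetric powers are derived, and brackets denote the class of the cohomology in $\KK(S)$.

By \eqref{coh}, $\mathcal C$ is a complex of representations of $S$ over $k=R/(z-1)$. Its class is $(L_1-L_0)-(L_0-L_{-1})=L$. The $r$-fold derived tensor power of $k$ over $R$ has homology $\bigwedge^*(k^r/k)$. A permutation $g$ has supertrace $\det(1-g\mid k^r/k)$ on it. This equals $r$ if $g$ is an $r$-cycle and $0$ otherwise. There are $(r-1)!$ such cycles, so $[\Sym_R^r\mathcal C]=\psi^rL$.
\end{proof}

\section{The remaining cells}

In this section $N=N_{Q,Q'}$ is any of the four functors. By Proposition \ref{zas} and excision, $NA_R$ is ULA for $A$ finite over $k$.

We say that a functor is \emph{filtered by} functors $X_n$ if it has a finite $\Fr$-stable filtration with graded pieces $X_n$, on which $\Fr$ acts in the natural way up to scalars in $k^\times$.

\begin{lem}\label{hecke}
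Let $V\in\Rep\hG$.
\begin{enumerate}
\item $T_VE_Q$ is filtered by the $E_QT_{V_n}$, and $C_QT_V$ is filtered by the $T_{V_n}C_Q$.
\item There is a functor $N^V$ that is filtered by the $NT_{V_n}$, and also by the $T_{V_n}N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is the argument of \cite{BG}. By base change, both composites are computed on the stack of modifications of $G$-bundles at a point $x$, with a $Q$-reduction of one of the two bundles. At geometric points, the reduction can be transported to the other bundle. Stratify by the change $n$ in the degree of the Levi bundle. These are the semi-infinite strata of \cite[VI.3]{FS}, and each is a union of components of the Hecke stack of $Q$.

Map such a stratum to the stack that remembers only the transported $Q$-bundle and the modification of $M$-bundles. This map is a twisted form of $\Gr_Q\to\Gr_M$. So the pushforward of $\cS_V$ is $\cS_{V_n}$, up to a shift and a Tate twist. The two pullbacks of $\mathrm{IC}_Q$ differ by the opposite shift and a Tate twist. The projection formula gives (1).

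(2) The functor $C_QT_VE_{Q'}$ is computed on the stack of modifications with a reduction of each bundle. The two bundles are identified away from $x$. So we can ask that the reductions be generically equal (if $Q=Q'$) or generically opposite (if $Q\neq Q'$). As in Section \ref{main}, this is a closed or open condition; the relevant section now has a pole of bounded order at $x$. Let $N^V$ be the functor defined by the complement of this locus.

Transporting a reduction does not change its generic fibre. So on each stratum of either stratification in (1), this complement is the preimage of the complement of the main cell of $\cY$. The computations in (1) therefore give the two filtrations.
\end{proof}

\begin{lem}\label{far}
There is a sign $\varepsilon=\varepsilon(Q,Q')$ with the following property. If $A$ and $B$ are supported on finitely many strata of $\Bun_M$, then $\RHom(T_y^{\varepsilon e}B,NT_y^{\varepsilon e}A)=0$ for $e\gg0$.
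\end{lem}

\begin{proof}
By symmetry we may assume that one of $Q,Q'$ is $P$, and we take $\varepsilon=1$. Let $\mathcal U\subset\Bun_M$ be a quasicompact open substack containing both supports. It suffices to show that a point of $\cY$ lies in the main cell if both of its Levi bundles lie in $\mathcal U\otimes y(\mathcal O(e))$.

The $P$-reduction gives a line subbundle $\mathcal L\subset\cV(\mathcal E)$ of degree $ew_0+O(1)$. The other reduction filters $\cV(\mathcal E)$ by $y$-weights. All graded pieces except the top line have slopes at most $e(w_0-1)+O(1)$. For large $e$, $\mathcal L$ has no nonzero map to any of them. If the other reduction is to $P$, then $\mathcal L$ is its top line, and the reductions agree. If it is to $\bP$, then $\mathcal L$ maps nontrivially to its top quotient, so \eqref{sec} is nonzero.
\end{proof}

\begin{lem}\label{FE}
Let $\Lambda\supset k$ be a field, $a\in\Lambda\smallsetminus k$, and $v\in\Rep\hM$. Then $E_PT_v\sigma\tw a\cong E_\bP T_v\sigma\tw a$. The spectral centre of $G$ acts on this object by evaluation at $\varphi_{\sigma\tw a}$.
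\end{lem}

\begin{proof}
The element $a$ is transcendental over $k$. So for $v=1$ the intertwining operator is an isomorphism, and the lemma holds. Suppose it holds for $v$, and apply $T_V$ with $V\in\Rep\hG$. By Lemma \ref{hecke}(1) and \eqref{twist}, $E_QT_{V_n\otimes v}\sigma\tw a$ is the summand of $T_VE_QT_v\sigma\tw a$ on which the generalized eigenvalues of $\Fr$ lie in $k^\times a^{fn}$. These cosets are distinct, and this description is the same for both $Q$. So the lemma holds for $V_n\otimes v$. Now use \eqref{gen}.
\end{proof}

\begin{lem}\label{tors}
For all $u,v\in\Rep\hM$, the complex $\Phi(T_uNT_v\sigma_R)$ is $R$-torsion.
\end{lem}

\begin{proof}
Put $A=T_v\sigma$ and $B=T_{u^\vee}\sigma$. The eigenvalues of $x$ on the generic fibre of $\Phi$ are principal units of $\bar K$. So we must show that, over $\bar K$,
\begin{equation}\label{van}
\RHom(B\tw a,NA\tw z)=0
\end{equation}
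for every principal unit $a$.

\emph{Case $a\ne z$.} It suffices to prove \eqref{van} with $N$ replaced by $Z_{Q,Q'}$ and by $C_QE_{Q'}$. By Proposition \ref{zas}, $Z_{Q,Q'}A\tw z=A\tw z$. We have $\RHom(B\tw a,A\tw z)=\RHom(\sigma\tw{a/z},T_uA\otimes\bar K)$. This vanishes by comparing central characters, since $a/z\notin k$.

Next suppose that
\[
\RHom(B\tw a,C_QE_{Q'}A\tw z)=\RHom(E_{\bar Q}B\tw a,E_{Q'}A\tw z)\neq0.
\]
By Lemma \ref{FE}, the spectral centre acts on the target through $\varphi_{\sigma\tw z}$. This character is not $k$-valued, since $\Fr$ has eigenvalues outside $k$ on $\hg\circ\varphi_{\sigma\tw z}$. If $a=1$, the source comes from a finite object over $k$, so the spectral centre acts on it through a finite-dimensional $k$-algebra. This is a contradiction.

So $a\notin k$, and Lemma \ref{FE} shows that $\varphi_{\sigma\tw a}$ and $\varphi_{\sigma\tw z}$ are $\hG$-conjugate. The eigenvalues of $\Fr$ on $\hg_n\circ\varphi_{\sigma\tw a}$ are those on $\hg_n\circ\varphi$ multiplied by $a^{fn}$. The principal units form a $\mathbb Q$-vector space that meets $k^\times$ trivially. Comparing eigenvalues shows first that $a$ is a rational power of $z$, and then, by looking at extreme degrees, that $a=z^{\pm1}$. If $a=z^{-1}$, then $\Fr$ has the same eigenvalues on $\hn\circ\varphi$ and on its dual $\hg_{<0}\circ\varphi$. Then $\det(\hn\circ\varphi)$ is unitary, contrary to hypothesis.

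\emph{Case $a=z$.} Apply Lemma \ref{hecke}(2) with $V=V^y$. The complex $\RHom(B_K,N^VA_K)$ has two filtrations, with graded pieces
\[
\RHom(B_K,NT_{V_n}A_K)\qquad\text{and}\qquad\RHom(T_{V_n^\vee}B_K,NA_K).
\]
By \eqref{twist}, the generalized eigenvalues of $\Fr$ on both lie in $k^\times z^{fn}$. So the pieces with the same $n$ are isomorphic. The top piece gives $\RHom(B_K,NT_yA_K)\cong\RHom(T_y^{-1}B_K,NA_K)$, and this holds for all finite $A,B$. Hence $\RHom(T_y^eB_K,NT_y^eA_K)$ is independent of $e\in\ZZ$. It vanishes by Lemma \ref{far}.
\end{proof}

\section{Proof of Proposition \ref{key}}

Call a bilinear form $b$ on $\KK(\hM)$ \emph{balanced} if $b(uV,v)=b(u,Vv)$ for all $V\in\KK(\hG)$. By Lemma \ref{tors} we may define
\[
n_{Q,Q'}(u,v)=\len(T_uN_{Q,Q'}T_v\sigma_R).
\]
These four forms are balanced by Lemma \ref{hecke}(2).

For each irreducible $v$, choose a $k[z^{\pm1}]$-linear map
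\[
J_v\colon E_PT_v\widetilde\sigma\to E_\bP T_v\widetilde\sigma
\]
that becomes an isomorphism over $k(z)$. This is possible by Lemma \ref{FE} and compactness. For $v=1$, take a nonzero multiple of $J_{\bP|P}$. The cone of $J_v$ is finite and torsion over $k[z^{\pm1}]$, hence finite over $k$. Let $D_v$ be its $(z-1)$-primary part, which is also the cone of $J_v$ over $R$. Extend $v\mapsto[D_v]$ additively. For $X$ finite over $k$, put
\[
a_u(X)=\len(T_uC_PX)-\len(T_uC_\bP X),\qquad h(u,v)=a_u(D_v).
\]
Finally, define
\[
H=h-n_{P,\bP}-n_{\bP,P}+n_{P,P}+n_{\bP,\bP}.
\]

\subsection*{Step 1: $h$ is balanced, and $h(\mathsf p(V^y)u,v)=0$}
By adjunction, $\Phi(T_uC_QX)$ is the $(z-1)$-primary part of $\RHom_k(E_{\bar Q}T_{u^\vee}\widetilde\sigma,X)$, with $z$ acting through the source. The triangle of $J_{u^\vee}$ therefore gives
\[
a_u(X)=\EP(D_{u^\vee},X).
\]
By Lemma \ref{hecke}(1), $a_{uV}(X)=a_u(T_VX)$. The second assertion now follows from Lemma \ref{EP}.

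For the first assertion we need $\EP(Y,T_VD_v)=\EP(Y,D_{Vv})$ for every finite $Y$ over $k$. The perfect complex $\RHom_R(Y\otimes R,E_QT_v\sigma_R)$ is torsion, by the action of the spectral centre as in the proof of Lemma \ref{tors}. Let $e_Q(v)$ be the alternating sum of the lengths of its cohomology. Then $\EP(Y,D_{Vv})=e_\bP(Vv)-e_P(Vv)$. Applying $T_V$ to the triangle of $J_v$ and using Lemma \ref{hecke}(1) gives the same value for $\EP(Y,T_VD_v)$.

\subsection*{Step 2: $H(u,v)$ depends only on $uv$}
Let $u,v$ be homogeneous with $\deg(uv)\ne0$. Then $\Phi(T_uT_v\sigma_R)=0$. By Proposition \ref{zas} and Lemma \ref{tors}, all four complexes $\Phi(T_uC_QE_{Q'}T_v\sigma_R)$ are torsion. So $h(u,v)$ is the sum of their lengths, with sign $+$ for $Q\ne Q'$ and $-$ for $Q=Q'$. Only the main cells survive in $H$. Thus
\begin{equation}\label{neg}
H(u,v)=\sum_{m>0}\beta(uv\,\psi^mL)+\sum_{m>0}\beta(uv\,\psi^mL')\qquad(\deg(uv)\neq0).
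\end{equation}
The right side is a balanced form defined for all $u,v$. Let $H_0$ be the difference of the two sides. It is balanced, and it vanishes unless $\deg(uv)=0$. If $\deg(uv)=-n$ and $V\in\Rep\hG$, then
\[
H_0(uV_n,v)=H_0(uV,v)=H_0(u,Vv)=H_0(u,V_nv).
\]
In other degrees both outer terms vanish. By \eqref{gen}, $H_0(u,v)=H_0(uv,1)$. So we may write $H(u,v)=H(uv)$, where $H$ is a linear functional on $\KK(\hM)$.

\subsection*{Step 3: a recurrence}
Call an element of $\KK(\hM)$ \emph{monic} if its top-degree component is a unit. Products of monic elements are monic, and $\mathsf p(V^y)$ is monic. We show that $H$ vanishes on an ideal generated by a monic element.

Let $y'$ run over the orbit of $y$ under the Weyl group of $\hG$. Identifying representations with their characters on a maximal torus, write
\[
\prod_{y'}(\mathsf T-y')=(\mathsf T-y)\,g(\mathsf T),\qquad g(\mathsf T)=\sum_ig_i\mathsf T^i.
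\]
The left side has coefficients in $\KK(\hG)$, and $g_i\in\KK(\hM)$. The element $g(y)=\prod_{y'\ne y}(y-y')$ is monic, since $\deg y'<\deg y$.

Balanced forms are linear functionals on the ring $\KK(\hM)\otimes_{\KK(\hG)}\KK(\hM)$. In this ring, the element $\Delta=\sum g_i\otimes y^i$ satisfies
\[
(1\otimes y-y\otimes1)\Delta=1\otimes\prod_{y'}(y-y')=0.
\]
So $(y^{-e}\otimes y^e)\Delta=\Delta$ for all $e\in\ZZ$. For any $w\in\KK(\hM)$ we get
\[
\sum_in_{Q,Q'}(g_iw,y^i)=\sum_in_{Q,Q'}(y^{-e}g_iw,y^{e+i}).
\]
By Lemma \ref{far}, the right side vanishes for $\varepsilon(Q,Q')e\gg0$. Hence
\[
H(g(y)w)=\sum_iH(g_iw,y^i)=\sum_ih(g_iw,y^i).
\]
By Step 1, $H$ vanishes on the ideal generated by the monic element $g(y)\,\mathsf p(V^y)$.

\subsection*{Step 4: $H(1)=\dim L$}
Define
\[
\zeta(w)=\sum_{m\in\ZZ}\beta(w\,\psi^mL).
\]
This sum is finite, because $L$ is concentrated in positive degrees. For the same reason $\zeta(1)=\beta(\psi^0L)=\dim L$. By \eqref{neg}, $\zeta$ and $H$ agree in negative degrees.

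The $L_i$ are $S$-subrepresentations of $\hn$. So the Cayley--Hamilton theorem gives
\[
\sum_i(-1)^i[{\textstyle\bigwedge^i}\hn]\,\psi^{m-i}L=0\qquad(m\in\ZZ).
\]
Hence $\zeta$ vanishes on the ideal generated by $\sum_i(-1)^i[\bigwedge^i\hn]$. This element is monic, with top component $\pm\det\hn$.

By Step 3, $H-\zeta$ vanishes on an ideal containing a monic element. Dividing by its top component, we find an element $1+w$ of this ideal with $w$ in negative degrees. Thus $(H-\zeta)(1)=-(H-\zeta)(w)=0$.

\subsection*{Step 5: $H(1)=o(\sigma)$}
Over the trivial $M$-bundles, $\cY$ is the stack $Q(F)\backslash G(F)/Q'(F)$, and the main cell is the double coset of $1$. Since $\sigma$ is supercuspidal, the geometric lemma shows that $i_1^*N_{Q,Q'}\sigma_R$ is either zero or a Weyl conjugate of $\sigma_R$. So $\Phi(N_{Q,Q'}\sigma_R)$ is a torsion-free module. By Lemma \ref{tors} it is zero. Therefore $H(1)=h(1,1)$, and the main cell identifies each of the four modules $\Phi(r_QI_{Q'}\sigma_R)$ with $\Phi(\sigma_R)=R$.

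For $Q=Q'$ this identification is evaluation at $1$. For $Q\neq Q'$ it is integration, over the unipotent radical of $Q$, of functions supported on the open cell. For such a function $\mathsf f\in I_P\sigma_R$ we have
\[
(J_{\bP|P}\mathsf f)(1)=\int_{\bar U(F)}\mathsf f(\bar u)\,d\bar u .
\]
So over $K$, the operator $J_{\bP|P}$ induces the scalar $1$ on $\Phi r_\bP$. Symmetrically, $J_{P|\bP}$ induces $1$ on $\Phi r_P$. Their composite is $j$, so $J_{\bP|P}$ induces $j(\sigma\otimes\chi_z)$ on $\Phi r_P$.

The map $J_1$ is $J_{\bP|P}$ times an element of $K^\times$, of valuation $e$, say. Taking lengths of cokernels gives
\[
h(1,1)=(e+o(\sigma))-e=o(\sigma).
\]
Together with Step 4, this gives $o(\sigma)=\dim L=d(\sigma\otimes|\xi|^\kappa)$. Proposition \ref{key} and Theorem \ref{A} are proved. \qed

\section{Applications}\label{app}

Now $G$ and $P$ are arbitrary again.

\begin{proof}[Proof of Theorem \ref{B}]
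For $\sigma$ in the discrete series, $\mu_\alpha$ is regular at $\sigma$ \cite[V.2]{W}. By Theorem \ref{A} for $M\subset M_\alpha$, its order there is $2m_0-m_1-m_{-1}$. This proves (1).

For (2), write $\hn_\alpha\circ\phi$ as a sum of representations $\rho\boxtimes\Sym^{a-1}\mathbb C^2$, with $\rho$ irreducible and bounded. Such a summand contributes $2$ to $2m_0-m_1-m_{-1}$ if it is trivial. It contributes $2-1-1=0$ if $\rho$ is trivial and $a\ge3$ is odd. In all other cases it contains none of the three characters. So $\mu_\alpha(\sigma)=0$ if and only if $\hn_\alpha\cap\Lie S_\phi\ne0$.

Let $\widehat A$ be the identity component of $Z(\hM)^{W_F}$. Its centralizer in $\hG$ is $\hM$. Since $\phi$ is discrete, $\widehat A$ is a maximal torus of $S_\phi^\circ$. Every root space of $S^\circ_\phi$ lies in some $\hn_\alpha$. The corresponding reflection is the unique nontrivial element of the Weyl group of $M$ in $M_\alpha$, namely the reflection in $\alpha$. Hence $W_\phi^\circ=W'_\sigma$.

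Let $w\in W(\sigma)$. By functoriality under isomorphisms, $w\varphi_\sigma$ is $\hM$-conjugate to $\varphi_\sigma$. A bounded parameter is determined up to conjugacy by its semisimplification. Indeed, polar decomposition recovers $\phi|_{W_F}$ and the restriction of $\phi$ to the diagonal torus of $SL_2$. By the theorem of Kostant and Malcev, the latter determines $\phi|_{SL_2}$ up to conjugacy in the centralizer of $\phi(W_F)$. So $w\phi$ is $\hM$-conjugate to $\phi$. This means that $w$ has a representative in $S_\phi$, that is, $w\in W_\phi$. Therefore $R_{\phi,\sigma}=W(\sigma)/W'_\sigma\cong R_\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Part (1) is immediate from Theorems \ref{A} and \ref{B}(1).

For (2), we may assume $s\neq0$. Reducibility then forces a pole of $\mu$ at $\sigma\otimes\delta_P^s$ \cite[\S5.4]{Si2}. By \eqref{sil}, the divisor of $s'\mapsto\mu(\sigma\otimes\delta_P^{s'})$ on the real line is $2[0]-[s]-[-s]$. Since $\delta_P=|\xi|$, Theorem \ref{A} writes this divisor as a sum of divisors
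\[
2[r]-[r+1/i]-[r-1/i],\qquad r\in\mathbb R,\quad\hn_i\neq0.
\]
So it has degree zero on every coset of $\frac1N\ZZ$. The coset of $s$ must therefore contain $0$.

For (3), we use Plancherel measures to determine a parameter, an idea found in \cite{GI}. By the Langlands classification we may assume that $\pi$ is tempered. Let $\varphi'$ be the semisimplification of its parameter in \cite{A2}. Let $\rho$ be an irreducible $r$-dimensional representation of $W_F$, and let $\tau$ be the corresponding supercuspidal representation of $GL_r(F)$. Then $\varphi_\tau=\rho$ by \cite[Theorem I.9.6]{FS}.

For $GL_r\times\mathrm{Sp}_{2n}\subset\mathrm{Sp}_{2n+2r}$ we have $\hn=(\mathrm{std}\otimes\mathrm{std})\oplus\bigwedge^2$. By \cite[Proposition 2.3.1]{A2} (see also \cite{AGIKMS}), the Plancherel measure of $\tau\boxtimes\pi$ is $\mu^{\Gal}(\rho\times\varphi')$, up to a constant. Compare this with Theorem \ref{A} and cancel the $\bigwedge^2$ factors. We find that $m_1+m_{-1}-2m_0$ takes the same value on $\rho\otimes(\mathrm{std}\circ\varphi_\pi)$ and on $\rho\otimes(\mathrm{std}\circ\varphi')$.

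Let $e_i$, for $i\in\ZZ$, be the difference of the multiplicities of $\rho^\vee|\cdot|^i$ in $\mathrm{std}\circ\varphi_\pi$ and $\mathrm{std}\circ\varphi'$. Applying the preceding equality to the twists of $\rho$ gives $e_{i+1}-2e_i+e_{i-1}=0$ for all $i$. The sequence has finite support, so it vanishes. Thus the two parameters are conjugate in $GL_{2n+1}(\mathbb C)$. They are then conjugate in $O_{2n+1}(\mathbb C)=SO_{2n+1}(\mathbb C)\times\{\pm1\}$, and hence in $SO_{2n+1}(\mathbb C)$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{A1} J. Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque 171--172 (1989).
\bibitem{A2} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.
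\bibitem{AP} A.-M. Aubert, R. Plymen, \emph{Plancherel measure for $GL(n,F)$ and $GL(m,D)$: explicit formulas and Bernstein decomposition}, J. Number Theory 112 (2005).
\bibitem{BZ} D. Ban, Y. Zhang, \emph{Arthur $R$-groups, classical $R$-groups, and Aubert involutions for $SO(2n+1)$}, Compos. Math. 141 (2005).
\bibitem{BFGM} A. Braverman, M. Finkelberg, D. Gaitsgory, I. Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. 8 (2002).
\bibitem{BG} A. Braverman, D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem{CL} K. F. Chao, W.-W. Li, \emph{Dual $R$-groups of the inner forms of $SL(N)$}, Pacific J. Math. 267 (2014).
\bibitem{Ch} Q. Chen, \emph{Spectral intertwining operators}, arXiv:2606.17560.
\bibitem{CG} K. Choiy, D. Goldberg, \emph{Transfer of $R$-groups between $p$-adic inner forms of $SL_n$}, Manuscripta Math. 146 (2015).
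\bibitem{CF} S. Cotner, T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.
\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, Ast\'erisque 466 (2026); arXiv:2102.13459.
\bibitem{Fu} C. Fu, \emph{Stability of elliptic Fargues--Scholze $L$-packets}, arXiv:2501.00652.
\bibitem{GI} W. T. Gan, A. Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. 195 (2014).
\bibitem{Ha} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.
\bibitem{HHS} L. Hamann, D. Hansen, P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.
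\bibitem{HKW} D. Hansen, T. Kaletha, J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem{Ke} C. D. Keys, \emph{$L$-indistinguishability and $R$-groups for quasisplit groups: unitary groups in even dimension}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).
\bibitem{L1} R. P. Langlands, \emph{Euler products}, Yale Univ. Press, 1971.
\bibitem{L2} R. P. Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. 544, 1976.
\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem{Oh} K. Ohara, \emph{On parameters of Hecke algebras for $p$-adic groups}, arXiv:2505.16040.
\bibitem{SS} P. Schneider, U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).
\bibitem{Sch} P. Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
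\bibitem{Sh} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).
\bibitem{Si2} A. Silberger, \emph{Introduction to harmonic analysis on reductive $p$-adic groups}, Math. Notes 23, Princeton, 1979.
\bibitem{Si} A. Silberger, \emph{Special representations of reductive $p$-adic groups are not integrable}, Ann. of Math. 111 (1980).
\bibitem{So} M. Solleveld, \emph{Parameters of Hecke algebras for Bernstein components of $p$-adic groups}, arXiv:2103.13113.
\bibitem{W} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\end{thebibliography}

\end{document}
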